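\documentclass[12pt,a4paper,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Cay}{\operatorname{Cay}}
\newcommand{\fgen}[1]{\left\langle #1 \right\rangle}
\newcommand{\ngen}[1]{\left\langle\!\left\langle #1 \right\rangle\!\right\rangle}

\title[Residually finite noetherian groups]{Residually finite noetherian groups\\ with Morse elements}
\author{Claude}
\date{Autonomous unpublished manuscript}

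\begin{document}

\begin{abstract}
We construct finitely generated, torsion-free, residually finite groups which are not cyclic and in which every subgroup is either cyclic or of finite index. This answers in the negative Kargapolov's 1965 question whether residually finite noetherian groups are virtually polycyclic. In our examples every non-trivial element is Morse, with a contraction function growing as slowly as one wishes, and no element is generalized loxodromic. The main tool is a small cancellation theorem which forces a given element of a torsion-free cubulated hyperbolic group into an arbitrary non-cyclic subgroup while keeping the group cubulated.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A single direction of negative curvature is often enough to give a group a very large supply of subgroups. The usual way to make this precise is to call an element \textbf{generalized loxodromic} if it is loxodromic for some acylindrical action on a hyperbolic space. A group with such an element is virtually cyclic or acylindrically hyperbolic \cite{Os16}, and in the second case it is SQ-universal and has non-abelian free normal subgroups \cite{DGO}.

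For an infinite order element $g$ of a finitely generated group, this property lies between two properties of the Cayley graph.
\begin{itemize}
\item It holds whenever $\fgen g$ is quasi-convex and strongly contracting \cite{BBF}.
\item It implies that $g$ is Morse \cite{Sisto}.
\end{itemize}
The gap between the two is measured by a sublinear contraction function \cite{ACGH}. Abbott and Hume \cite[Theorem 1.1]{AH} showed that no unbounded contraction function, however slow, forces an element to be generalized loxodromic. Their examples are small cancellation groups, so they have other generalized loxodromic elements \cite{GS}. Abbott and Zbinden \cite{AZ} recently found a Morse local-to-global group with a Morse element and no generalized loxodromic element. At the far extreme, Olshanskii, Osin and Sapir \cite{OOS} built \textbf{torsion-free Tarski monsters}, that is, non-abelian groups whose non-trivial proper subgroups are all infinite cyclic, in which every non-trivial element is Morse.

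Tarski monsters have no proper subgroups of finite index, and the small cancellation arguments which produce them give no way of finding new finite quotients along the way. In this paper we show how to destroy all non-cyclic subgroups of infinite index while keeping the group residually finite.

\subsection{Noetherian groups}
A group is \textbf{cubulated} if it acts properly and cocompactly on a CAT(0) cube complex. Free groups of finite rank and fundamental groups of closed hyperbolic manifolds of dimension two or three are cubulated and hyperbolic \cite{BW}. A subgroup is \textbf{separable} if it is an intersection of finite index subgroups. Our main result is the following.

\begin{theorem}\label{thm:main}
Every non-cyclic, torsion-free, cubulated hyperbolic group has a non-abelian, torsion-free quotient $Q$ such that
\begin{enumerate}[(1)]
\item every subgroup of $Q$ is cyclic or has finite index; and
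\item every subgroup of $Q$ is separable. In particular, $Q$ is residually finite.
\end{enumerate}
\end{theorem}

A group is \textbf{noetherian} if all its subgroups are finitely generated. Virtually polycyclic groups are noetherian, and they were the only known examples until Olshanskii constructed the first Tarski monster \cite{Ol79}. They are also residually finite, and in the first edition of the Kourovka Notebook Kargapolov asked whether these two properties characterize them \cite[Problem 1.31]{Kou}. The answer is positive for linear groups, by the Tits alternative. To our knowledge the general case has remained open.

\begin{corollary}\label{cor:kargapolov}
There are $2^{\aleph_0}$ isomorphism classes of $2$--generated, torsion-free, residually finite, noetherian groups which are not virtually polycyclic.
\end{corollary}

The closest earlier result is due to Ershov and Jaikin-Zapirain \cite{EJ}, who used generalized Golod--Shafarevich groups to construct infinite, finitely generated, residually finite torsion groups in which every \emph{finitely generated} subgroup is finite or of finite index. That property does not rule out infinite locally finite subgroups, so it does not give the maximum condition.

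Theorem \ref{thm:main} also shows that Mal'cev's theorem \cite{Mal}, that all subgroups of a virtually polycyclic group are separable, has no converse for finitely generated groups. The converse does hold for finitely generated soluble groups \cite{JW}.

\subsection{Contraction}
The groups $Q$ have no non-abelian free subgroups, so by the first fact above none of their non-trivial cyclic subgroups is quasi-convex and strongly contracting. Our next result says that all of them can come arbitrarily close (see \S\ref{sec:contraction} for the definitions).

\begin{theorem}\label{thm:contraction}
Let $\rho\colon[0,\infty)\to[0,\infty)$ be non-decreasing, unbounded and sublinear, and fix a finite generating set $S$ of the hyperbolic group in Theorem \ref{thm:main}. Then $Q$ can be chosen so that, for every $a\in Q\setminus\set1$, the subgroup $\fgen a$ is undistorted and $(\rho+C_a)$--contracting in $\Cay(Q,S)$ for some constant $C_a$. Thus every non-trivial element of $Q$ is Morse. No element of $Q$ is generalized loxodromic.
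\end{theorem}

So the phenomenon of \cite[Theorem 1.1]{AH} can occur for all non-trivial elements of a residually finite group at once.

\subsection{Cubulated small cancellation quotients}
We obtain $Q$ as a direct limit of hyperbolic groups, following Olshanskii \cite{Ol93}. At each stage we put aside a finite quotient which all later relations must respect, as in \cite{OO,EJ}. For this to work, each hyperbolic group in the sequence needs enough finite quotients. This cannot be taken for granted: a hyperbolic group which is not residually finite has recently been announced \cite{OAI}. By the theorems of Agol \cite{Agol} and Haglund--Wise \cite{HaW}, it is enough to stay among cubulated groups, and we prove that this is possible.

\begin{theorem}\label{thm:quotient}
Let $G$ be a torsion-free cubulated hyperbolic group, $H\leq G$ a non-cyclic subgroup, $t\in G$, and $B\subset G$ a finite set. There is $w\in H$ such that $G/\ngen{tw}$ is torsion-free, hyperbolic and cubulated, and the quotient map is injective on $B$.
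\end{theorem}

Many small cancellation quotients of cubulated groups are known to be cubulated, by Wise's theory \cite{Wi04,Wi21} and its developments \cite{MS,FW,Ar}. The method extends each hyperplane across a relator to the antipodal edge, and it requires that relators do not run alongside hyperplanes for long. In Theorem \ref{thm:quotient} the subgroup $H$ is arbitrary. It may stabilize a hyperplane, in which case almost all of the relator runs alongside that hyperplane. This case has to be faced, since in the limit every non-cyclic hyperplane stabilizer must acquire finite index. We deal with it by changing the cube complex.

\begin{theorem}\label{thm:avoid}
Let $G$ be a torsion-free cubulated hyperbolic group and let $u\in G\setminus\set1$. Then $G$ acts properly and cocompactly on a CAT(0) cube complex in which no non-trivial power of $u$ stabilizes a hyperplane.
\end{theorem}

The new walls are assembled from pieces of old hyperplanes. A related bending construction was used by Fioravanti and Hagen \cite{FH} to deform cubulations.

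If no finite quotients are put aside, the same construction gives genuine Tarski monsters which are approximable by finite groups.

\begin{theorem}\label{thm:sofic}
Every non-cyclic, torsion-free, cubulated hyperbolic group has a quotient which is a simple torsion-free Tarski monster and is locally embeddable into finite groups, hence sofic.
\end{theorem}

\subsection{Questions}
Our methods leave the following open.
\begin{enumerate}
\item Is there an infinite, finitely generated, residually finite \emph{torsion} group all of whose infinite subgroups have finite index? We have no control over the orders of the finite quotients which are put aside. Making elements periodic may therefore create involutions, and with them ascending chains of finite subgroups.
\item Is there a finitely presented group as in Corollary \ref{cor:kargapolov}? Our examples are not finitely presented.
\item Is every Morse element of a finitely generated \emph{linear} group generalized loxodromic?
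\end{enumerate}

\subsection*{Plan of the paper}
The results we quote are collected in \S\ref{sec:prelim}. We prove Theorem \ref{thm:avoid} in \S\ref{sec:walls}. In \S\ref{sec:quotients} we prove Theorem \ref{thm:step}, a version of Theorem \ref{thm:quotient} which also controls contraction. The remaining statements are deduced in \S\ref{sec:limits}.

\section{Preliminaries}\label{sec:prelim}

Graphs are regarded as geodesic spaces with edges of length one, and $\mathcal N_\kappa(Y)$ is the closed $\kappa$--neighborhood of $Y$. The trivial group counts as cyclic. We use freely that torsion-free virtually cyclic groups are cyclic, and that abelian subgroups of torsion-free hyperbolic groups are cyclic.

\subsection{Hyperbolic groups}
We refer to \cite{CDP} for thin polygons, the stability of quasi-geodesics, and the local-to-global principle for quasi-geodesics. A special case of the last is that a broken geodesic with bounded Gromov products at its corners and sufficiently long segments is a uniform quasi-geodesic.

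Let $\sigma$ be a geodesic and $Y$ a $q$--quasi-convex set in a $\delta$--hyperbolic graph. The \textbf{overlap} of $Y$ on $\sigma$ is the smallest subsegment of $\sigma$ containing the closest point projection of $Y$. There is a constant $c=c(\delta,q)$ with the following standard properties. Projection to $\sigma$ increases distances by at most $c$. If the overlap is longer than $c$, or if $Y$ meets $\sigma$, then the overlap lies in $\mathcal N_c(Y)$. If $Y$ is itself a geodesic, then the overlaps of $Y$ on $\sigma$ and of $\sigma$ on $Y$ have the same length up to $c$.

We say that a subgroup $K\leq G$ \textbf{avoids} an element $u$ if $K$ contains no conjugate of any $u^i$ with $i\neq0$.

\begin{lemma}\label{lem:pigeonhole}
Let $G$ be finitely generated and suppose that $K$ avoids $u$. For every $\kappa$ there is $j$ such that no set $\set{g,gu,\dots,gu^j}$ lies in the $\kappa$--neighborhood of a left coset of $K$.
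\end{lemma}

\begin{proof}
We may assume that the coset is $K$. Let $j$ be the cardinality of the ball of radius $\kappa$. If the set lies in $\mathcal N_\kappa(K)$, then two of its elements $gu^i$ and $gu^{i'}$, with $i\neq i'$, lie in the same right coset of $K$. Hence $gu^{i-i'}g^{-1}\in K$.
\end{proof}

A subgroup $P\leq G$ is \textbf{malnormal} if $P\cap gPg^{-1}=\set1$ for all $g\notin P$. A similar pigeon-hole argument shows that in this case the $\kappa$--neighborhoods of two distinct left cosets of $P$ meet in a set whose diameter is bounded in terms of $\kappa$.

\begin{theorem}[{\cite[Theorem C]{Kap}}]\label{thm:kapovich}
Every non-cyclic subgroup of a torsion-free hyperbolic group $G$ contains a free subgroup of rank two which is quasi-convex and malnormal in $G$.
\end{theorem}

\subsection{Small cancellation theory}
Let $G$ be a torsion-free hyperbolic group with a finite generating set $S$. Let $(r_n)$ be a sequence of words in $S^{\pm1}$, and let $p_n$ be the bi-infinite path in $\Cay(G,S)$ which passes through $\fgen{r_n}$ and is labeled by $\cdots r_nr_nr_n\cdots$.

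\begin{definition}\label{def:sc}
We call $(r_n)$ a \textbf{small cancellation sequence} if the lengths $\abs{r_n}$ tend to infinity, the paths $p_n$ are quasi-geodesics with constants independent of $n$, and for every $\kappa$
\[
\sup_{g\notin\fgen{r_n}}\diam\big(p_n\cap\mathcal N_\kappa(gp_n)\big)=o(\abs{r_n}).
\]
\end{definition}

Such words satisfy Olshanskii's condition $C_1(\varepsilon,\mu,\lambda,c,\rho)$ for fixed $\lambda,c$ and any given $\varepsilon,\mu,\rho$, once $n$ is large. The following is therefore contained in \cite[\S\S6--7]{Ol93}; see also \cite[Lemmas 4.4, 5.1 and 6.3]{Os10}. Its second part is Greendlinger's lemma.

\begin{theorem}\label{thm:sc}
Let $(r_n)$ be a small cancellation sequence and let $N_n=\ngen{r_n}$.
\begin{enumerate}[(1)]
\item For large $n$, the group $G/N_n$ is torsion-free and hyperbolic.
\item For every $\mu>0$ there is $\kappa$ such that the following holds for large $n$. Every geodesic joining two distinct elements of a coset of $N_n$ passes within $\kappa$ of both endpoints of a subpath of a translate of $p_n$ whose length is between $(1-\mu)\abs{r_n}$ and $\abs{r_n}$.
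\end{enumerate}
\end{theorem}

\subsection{Cube complexes}
Distances and geodesics in a CAT(0) cube complex are always taken in its $1$--skeleton. The \textbf{carrier} of a hyperplane is the subgraph spanned by the endpoints of its dual edges, and distance to a hyperplane means distance to its carrier. A geodesic crosses each hyperplane at most once, and carriers and halfspaces are convex \cite{Sa95}. After a cubical subdivision, every automorphism without a fixed point translates along a geodesic, called a \textbf{combinatorial axis} \cite{Hag}. If a hyperbolic group acts properly and cocompactly, then hyperplane stabilizers act cocompactly on their carriers and so are quasi-convex.

\begin{theorem}[\cite{Agol,HaW,Min}]\label{thm:separable}
Let $G$ be a cubulated hyperbolic group. If $K_1,K_2\leq G$ are quasi-convex and $g\in G$, then $K_1gK_2$ is closed in the profinite topology.
\end{theorem}

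Here \cite{Agol,HaW} give separability of quasi-convex subgroups, and \cite[Theorem 1.1]{Min} extends it to products. An \textbf{oriented} hyperplane is one with a chosen positive side.

\begin{corollary}\label{cor:far}
Let a hyperbolic group $G$ act properly and cocompactly on a CAT(0) cube complex, and let $R\geq0$. There is a finite index normal subgroup $G'$ such that any two distinct oriented hyperplanes in the same $G'$--orbit are at distance greater than $R$.
\end{corollary}

\begin{proof}
Let $K$ be the stabilizer of an oriented hyperplane $\Sigma$. The elements $g\notin K$ with $d(\Sigma,g\Sigma)\leq R$ form finitely many double cosets of $K$, so some finite index normal subgroup contains none of them. There are finitely many orbits of oriented hyperplanes.
\end{proof}

Suppose that a hyperbolic group $\Gamma$ acts freely and cocompactly on a connected, locally finite graph. By a \textbf{wall} we mean a non-empty set $C$ of edges such that
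\begin{itemize}
\item every closed path traverses edges of $C$ an even number of times;
\item $C$ is quasi-convex; and
\item the stabilizer of $C$ has finitely many orbits on $C$.
\end{itemize}
By the first condition $C$ divides the vertices into two sets, and two vertices are \textbf{separated} by $C$ exactly when a path between them traverses $C$ an odd number of times. The next statement combines Sageev's construction and cocompactness theorem with the usual criterion for properness.

\begin{theorem}[\cite{Sa95,Sa97,HrW}]\label{thm:sageev}
Let $\mathcal W$ be a union of finitely many $\Gamma$--orbits of walls. Suppose that the number of walls of $\mathcal W$ separating two vertices tends to infinity with their distance. Then $\Gamma$ acts properly and cocompactly on a CAT(0) cube complex in which each hyperplane stabilizer stabilizes a wall of $\mathcal W$.
\end{theorem}

\subsection{$\rho$--contraction}\label{sec:contraction}
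Let $Y$ be a set of vertices in a graph, and write $\pi_Y(x)$ for the set of points of $Y$ closest to $x$. Let $\rho$ be non-decreasing and \textbf{sublinear}, meaning that $\rho(s)/s\to0$. Then $Y$ is \textbf{$\rho$--contracting} if all vertices $x,z$ with $d(x,z)\leq d(x,Y)$ satisfy
\[
\diam\big(\pi_Y(x)\cup\pi_Y(z)\big)\leq\rho(d(x,Y)).
\]
When $\rho$ is a constant $D$ we say that $Y$ is \textbf{$D$--contracting}, or \textbf{strongly contracting}. Quasi-convex subsets of hyperbolic graphs are strongly contracting.

The set $Y$ is \textbf{Morse} if every quasi-geodesic with endpoints in $Y$ stays within a distance of $Y$ which depends only on its quasi-geodesic constants. Every $\rho$--contracting set is Morse \cite[Theorem 1.4]{ACGH}. An infinite order element $a$ is \textbf{Morse} if $\fgen a$ is undistorted and Morse.

\section{Constructing walls which avoid an element}\label{sec:walls}

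In this section we prove Theorem \ref{thm:avoid}. The new walls will be components of a level set of a function which counts signed crossings with a sparse family of hyperplanes. We first show that sparseness makes such sets quasi-convex.

\begin{lemma}\label{lem:union}
For all $\delta$ and $k$ there are $R_0$ and $q$ with the following property. Let $V$ be a set of vertices which spans a connected subgraph of a $\delta$--hyperbolic graph. Suppose that $V$ is a union of convex sets, at most $k$ of which meet any ball of radius $R_0$. Then $V$ is $q$--quasi-convex.
\end{lemma}

\begin{proof}
Choose an integer $D=D(\delta,k)\geq1$ such that, in a geodesic polygon with at most $2k$ sides, each vertex on one side is within $D$ of a vertex on another. A \emph{chain} is a finite sequence in $V$ whose consecutive terms are at distance at most $D$, and its length is the sum of these distances. Join two given points of $V$ by a shortest chain. Let $x,y$ be two of its terms such that the subchain between them has length $\ell\leq R_0$. We claim that
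\begin{equation}\label{eq:local}
\ell\leq k\,d(x,y)+13k^2D.
\end{equation}

The subchain meets at most $k$ of the convex sets. Starting at $x$, choose a convex set containing the current term, follow a geodesic to the last term of the subchain lying in that set, jump to the next term, and repeat. This gives another shortest chain from $x$ to $y$. It consists of at most $k$ geodesics $s_1,s_2,\dots$ with vertices in $V$, joined by jumps of length at most $D$. Together with $[x,y]$ these form a polygon with at most $2k$ sides.

Each vertex $z$ of $s_j$ is within $D$ of a vertex $z'$ on another side. If $z'$ lies on some $s_i$, then by minimality the portion of the chain between $z$ and $z'$ has length at most $D$, so $z$ is within $D$ of an end of $s_j$. The vertices $z$ for which $z'$ lies on a given jump form a set of diameter at most $3D$. Those for which $z'\in[x,y]$ form a set of diameter at most $d(x,y)+2D$. Hence $s_j$ has length at most $d(x,y)+12kD$, and \eqref{eq:local} follows.

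Connecting consecutive terms of the original chain by geodesics thus gives a path in $\mathcal N_D(V)$ which is a local quasi-geodesic at scale $R_0-2D$, with constants depending only on $\delta$ and $k$. If $R_0$ is large, it is a global quasi-geodesic, and so is uniformly close to every geodesic with the same endpoints.
\end{proof}

For the rest of the section, $G$ is a torsion-free hyperbolic group acting properly and cocompactly, hence freely, on a CAT(0) cube complex $X$, and $u\in G\setminus\set1$. After subdividing, $u$ has a combinatorial axis $\beta$. We call a finite geodesic $\gamma'$ \textbf{cut} if there is a wall $C$ such that
\begin{itemize}
\item the stabilizer of $C$ avoids $u$; and
\item every geodesic containing $\gamma'$ has exactly one edge in $C$, and this edge lies in $\gamma'$.
\end{itemize}

\begin{proposition}\label{prop:cut}
Every bi-infinite geodesic $\gamma$ in $X$ has a cut subsegment.
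\end{proposition}

\begin{proof}
\emph{Step 1: families which translates of $\beta$ cross monotonically.}
Let $\Sigma$ be an oriented hyperplane which $\beta$ crosses positively, and let $K$ be its stabilizer. The elements $g$ such that $\beta$ crosses $g\Sigma$ negatively form finitely many double cosets $\fgen ugK$, none of which contains $1$. By Theorem \ref{thm:separable} and Corollary \ref{cor:far}, there is a finite index normal subgroup $G_0$ which contains no such element, and such that distinct members of $G_0\Sigma$ have disjoint carriers.

Let $g_1,\dots,g_m$ represent the cosets of $G_0$, and put $\mathcal H_i=G_0g_i\Sigma$. If $g\in G_0g_i$, then $\mathcal H_i=gG_0\Sigma$. So $g\beta$ crosses members of $\mathcal H_i$ only positively, and it crosses infinitely many of them in each direction. Let $R_0$ and $q$ be given by Lemma \ref{lem:union} for $k=(m+1)2^m$.

\smallskip
\emph{Step 2: the segment.}
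Boundedly many carriers meet any ball of radius $q$, so only finitely many hyperplanes contain a subray of $\gamma$ in their $q$--neighborhood. Hence there is an edge $e_0$ of $\gamma$, dual to a hyperplane $\Sigma_0$, and a subsegment $\gamma'=[y_-,y_+]$ containing $e_0$, such that $d(y_\pm,\Sigma_0)>q$. Let $o$ be an endpoint of $e_0$, and orient $\Sigma_0$ so that $o$ is on its negative side. Fix
\[
R\geq\max\set{2R_0,\ d(y_-,y_+)+q}.
\]

For a family of oriented hyperplanes, its \emph{counting function} assigns to a vertex $x$ the signed number of members crossed by a path from $o$ to $x$. If the family is invariant under a subgroup, then its counting function $f$ satisfies $f(gx)=f(x)+\chi(g)$ for a homomorphism $\chi$ from that subgroup to $\Z$.

\smallskip
\emph{Step 3: sparse subfamilies.}
The counting function of $\mathcal H_i$ is $1$--Lipschitz, and it takes just two values $h,h+1$ on the carrier of a member of $\mathcal H_i$. We call $h$ the \emph{height} of that member. For $g\in G_0g_i$, the line $g\beta$ crosses exactly one member of $\mathcal H_i$ of each height.

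Let $G_1\leq G_0$ be given by Corollary \ref{cor:far} for $R$, and let $d=[G:G_1]$. Each $\mathcal H_i$ consists of at most $d$ orbits of $G_1$, and we color these by distinct residues modulo $d$. For $g\in G_0g_i$, the element $gu^dg^{-1}\in G_1$ preserves $g\beta$ and all colors. It shifts heights in $\mathcal H_i$ by the number $p>0$ of members of $G_0\Sigma$ which $\beta$ crosses in one period of $u^d$. So the members of $\mathcal H_i$ which $g\beta$ crosses at heights divisible by $p$ all have the same color.

Choose a multiple $M\geq R+2$ of $p$. For $1\leq i\leq m$, let $\mathcal S_i$ consist of the members of $\mathcal H_i$ which, for some $j\in\Z$, have height $(2j+1)M$ and color $j$ modulo $d$. Put $\mathcal S_0=G_1\Sigma_0$ and $\mathcal S=\mathcal S_0\cup\dots\cup\mathcal S_m$. Then:
\begin{enumerate}[(a)]
\item distinct members of any one $\mathcal S_i$ are at distance greater than $R$;
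\item $\Sigma_0\in\mathcal S_0$ is the only member of any of these families within $R$ of $o$; and
\item if $g\in G_0g_i$, then $g\beta$ crosses some member of $\mathcal S_i$, and all such crossings are positive.
\end{enumerate}
For (a) with $i\geq1$, note that two members either have heights differing by at least $2M$ or lie in the same $G_1$--orbit.

\smallskip
\emph{Step 4: the level set.}
The elements of $G_1$ which shift all heights by multiples of $2dM$ preserve every $\mathcal S_i$. So some finite index normal subgroup $G_2$ of $G$ preserves every $\mathcal S_i$. Let $F_i$ be the counting function of $\mathcal S_i$, let $\psi_i\colon G_2\to\Z$ be the associated homomorphism, and let $l=[G:G_2]$. By (c), the vector $(\psi_0,\dots,\psi_m)$ is non-zero on every $G$--conjugate of $u^l$. These conjugates fall into finitely many $G_2$--conjugacy classes. We can therefore choose positive integers $c_i$ such that $\psi=\sum c_i\psi_i$ vanishes on none of them. Then $\ker\psi$ avoids $u$.

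Put $F=\sum c_iF_i$, and let $E$ be the set of edges joining $\set{F\leq0}$ to $\set{F>0}$. By (b), $e_0\in E$. Consider the equivalence relation on $E$ generated by lying in a common square, and let $C$ be the class of $e_0$. Every square has an even number of edges in $C$. As $X$ is simply connected, the same holds for every closed path.

The function $F$ is bounded on the endpoints of edges of $E$, so $\ker\psi$ has finitely many orbits on $E$. Since $\ker\psi$ permutes the classes, the stabilizer of $C$ in $\ker\psi$ has finitely many orbits on $C$. It therefore has finite index in the stabilizer of $C$ in $G$, and so the latter avoids $u$.

\smallskip
\emph{Step 5: quasi-convexity and separation.}
Divide the edges dual to each member of $\mathcal S$ into \emph{patches}, putting two edges in the same patch when no other member of $\mathcal S$ separates them. The endpoints of the edges of a patch form a convex set, since it is the intersection of a carrier with halfspaces. A patch is connected through squares, and $F$ is constant on each of its two sides. Hence $C$ is a union of patches.

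By (a), a ball of radius $R_0$ meets the carriers of at most $m+1$ members of $\mathcal S$, and only these can separate two of its vertices. So it meets at most $(m+1)2^m$ patches. The set $V$ of endpoints of edges of $C$ spans a connected subgraph, so it is $q$--quasi-convex by Lemma \ref{lem:union}. Thus $C$ is a wall.

By (b) and the choice of $R$, we have $d(y_\pm,V)>q$, and $e_0$ is the only edge of $\gamma'$ in $C$. If a geodesic containing $\gamma'$ met $V$ beyond $y_+$ or $y_-$, then that point would lie on a geodesic from $o\in V$ to another point of $V$, contradicting quasi-convexity. So $\gamma'$ is cut.
\end{proof}

We finish with a compactness argument in the style of Bergeron and Wise \cite{BW}.

\begin{proof}[Proof of Theorem \ref{thm:avoid}]
There is $T$ such that every geodesic of length $T$ has a cut subsegment. Otherwise we could take longer and longer geodesics with no cut subsegment, translate their midpoints into a fixed bounded set, and pass to a limit which contradicts Proposition \ref{prop:cut}.

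There are finitely many $G$--orbits of cut segments of length at most $T$. Choose a wall for a representative of each, and let $\mathcal W$ be the union of the orbits of these walls. Two vertices at distance at least $jT$ are separated by at least $j$ walls of $\mathcal W$. Now apply Theorem \ref{thm:sageev}.
\end{proof}

\section{Constructing cubulated quotients}\label{sec:quotients}

The following result contains Theorem \ref{thm:quotient}. For the application to contraction, it is essential that $D$ does not depend on $R$.

\begin{theorem}\label{thm:step}
Let $G$ be a torsion-free cubulated hyperbolic group with a finite generating set $S$. Let $H\leq G$ be non-cyclic, let $t\in G$, and let $A\subset G\setminus\set1$ be finite. There is a constant $D$ such that for every $R$ there is $w\in H$ for which $\bar G=G/\ngen{tw}$ has the following properties.
\begin{enumerate}[(1)]
\item $\bar G$ is torsion-free, hyperbolic and cubulated.
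\item The quotient map is injective on the ball of radius $R$.
\item For each $a\in A$, the quotient map is isometric on $\fgen a$, and the image of $\fgen a$ is $D$--contracting in $\Cay(\bar G,S)$.
\end{enumerate}
\end{theorem}

If $t\in H$ we take $w=t^{-1}$, so that $\bar G=G$. We assume from now on that $t\notin H$.

\subsection{The relators}
By Theorem \ref{thm:kapovich}, $H$ contains a free group $P=\fgen{u_0,v}$ of rank two which is quasi-convex and malnormal in $G$. If non-trivial powers of $u_0v^j$ and $u_0v^{j'}$ are conjugate in $G$, then they are conjugate in $P$, and abelianizing $P$ gives $j=j'$. So we can choose $u=u_0v^j$ such that $\fgen a$ avoids $u$ for every $a\in A$. Note that $u,v$ is a basis of $P$. Fix words in $S^{\pm1}$ representing $t$, $u$ and $v$, and put
\[
w_n=u^{n+1}v\,u^{n+2}v\cdots u^{2n}v,\qquad r_n=tw_n.
\]
The length of $r_n$ is comparable to $n^2$.

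\begin{lemma}\label{lem:relators}
After discarding finitely many terms, $(r_n)$ is a small cancellation sequence.
\end{lemma}

\begin{proof}
The path $p_n$ alternates between segments labeled $t$ and \emph{blocks} labeled $w_n$. Since $P$ is quasi-convex and $w_n$ is reduced in $u,v$, the blocks are uniform quasi-geodesics. They lie uniformly close to the cosets $r_n^jtP$, and consecutive cosets are distinct because $t\notin P$. By malnormality, consecutive blocks fellow travel for only a bounded distance. So $p_n$ is a uniform quasi-geodesic for large $n$.

Fix $\kappa$, and suppose that $p_n\cap\mathcal N_\kappa(gp_n)$ has diameter at least $Cn$, where $C$ is a large constant depending on $\kappa$. Blocks are much longer than $Cn$. So some block of $p_n$ and some block of $gp_n$ fellow travel for a distance at least $C'n$, where $C'\to\infty$ as $C\to\infty$. After multiplying $g$ on both sides by powers of $r_n$, these are the block from $t$ to $tw_n$ and its translate by $g$.

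Malnormality gives $g'=t^{-1}gt\in P$. If $C$ is large enough, the segments $[1,w_n]$ and $g'[1,w_n]$ in the Cayley tree of $P$ then share at least $4n+2$ edges. Their intersection therefore contains a subword $vu^jv$. The word $w_n$ is positive and contains each such subword only once, so $g'=1$. Thus the original element $g$ lies in $\fgen{r_n}$, and the supremum in Definition \ref{def:sc} is $O(n)=o(\abs{r_n})$.
\end{proof}

Write $N=\ngen{r_n}$ and $\bar G=G/N$. By Theorem \ref{thm:sc}, if $n$ is large then $\bar G$ is torsion-free and hyperbolic, and Theorem \ref{thm:step}(2) holds. It remains to prove (3) and to cubulate $\bar G$.

\subsection{Geodesics in the quotient}
Let $X$ be a connected, locally finite graph on which $G$ acts freely and cocompactly. It will be first $\Cay(G,S)$ and then the $1$--skeleton of a cube complex. Put $Z=X/N$, and write $\bar x$ for the image of $x$ in $Z$. Let $L$ be the stable translation length of $r_n$ on $X$. It is comparable to $\abs{r_n}$.

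\emph{For the rest of this section $n$ is large. We write $O(1)$ for quantities bounded independently of $n$, and $o(L)$ for quantities whose ratio to $L$ tends to zero as $n\to\infty$. These bounds are uniform over all the points, geodesics, axes and hyperplanes considered.}

For each coset $g\fgen{r_n}$, choose a geodesic in $X$ joining the fixed points at infinity of $gr_ng^{-1}$. We call these geodesics \textbf{axes}. Each is at Hausdorff distance $O(1)$ from the image of $gp_n$ under a fixed orbit map, and the elements $gr_n^{\pm1}g^{-1}\in N$ translate along it by $L$, up to an error $O(1)$. Axes have the following properties.
\begin{enumerate}[(P1)]
\item The overlap of one axis on another has length $o(L)$.
\item If $y\in X$ and $h\in N\setminus\set1$, then some axis has an overlap of length at least $0.99L$ on $[y,hy]$.
\item The overlap of an axis on a lift of a geodesic of $Z$ has length at most $L/2+O(1)$.
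\end{enumerate}
Indeed, (P1) is Lemma \ref{lem:relators}, and (P2) is Theorem \ref{thm:sc}(2) with $\mu$ chosen small in terms of $X$. For (P3), a geodesic of length $s\leq L$ which follows an axis has endpoints whose images in $Z$ are at distance at most $L-s+O(1)$.

We call a geodesic in $X$ \textbf{reduced} if the overlap of every axis on it has length at most $0.6L$. The next lemma is a form of the familiar description of bigons in small cancellation groups as ladders.

\begin{lemma}\label{lem:ladder}
Let $\sigma=[x,y]$ be a reduced geodesic in $X$, and let $\tau$ be a geodesic in $Z$ from $\bar x$ to $\bar y$. There are lifts $\tau_0,\dots,\tau_m$ of terminal segments of $\tau$, and axes $\alpha_1,\dots,\alpha_m$, such that:
\begin{enumerate}[(1)]
\item $\tau_0$ is the lift of $\tau$ starting at $x$, and $\tau_m$ ends at $y$;
\item $\alpha_i$ passes within $O(1)$ of both $\tau_{i-1}$ and $\tau_i$, and its overlap on $\sigma$ has length at least $L/4$; and
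\item every point of $\sigma$ is within $O(1)$ of some $\tau_i$ or of the overlap of some $\alpha_i$ on $\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
We construct the $\tau_i$ inductively, so that each starts within $0.02L$ of $\sigma$. Suppose that $\tau_i$ ends at $hy$, where $h\in N$. If $h=1$ we stop.

Otherwise, thinness of quadrilaterals divides $[hy,y]$ into three consecutive parts. The first lies within $O(1)$ of $\tau_i$, the second has length at most $0.02L+O(1)$, and the third lies within $O(1)$ of $\sigma$. By (P2), some subsegment $[p,q]$ of $[hy,y]$ of length $0.99L$ lies within $O(1)$ of an axis $\alpha_{i+1}$. Both $\tau_i$ and $\sigma$ are reduced, so the first and third parts each contain at most $0.6L+O(1)$ of $[p,q]$. Hence each contains at least $0.37L-O(1)$ of it.

In particular, the overlap of $\alpha_{i+1}$ on $\sigma$ is longer than $L/4$, the point $q$ is within $O(1)$ of $\sigma$, and $p$ is within $O(1)$ of a point $p'\in\tau_i$ at distance at least $L/4$ from the start of $\tau_i$. Let $g\in N$ translate by $L$ along $\alpha_{i+1}$, in the direction from $p$ to $q$. Then $d(gp',q)\leq0.01L+O(1)$. Define $\tau_{i+1}$ to be the translate by $g$ of the part of $\tau_i$ after $p'$. It starts within $O(1)$ of $\alpha_{i+1}$ and within $0.02L$ of $\sigma$. The lengths of the $\tau_i$ drop by at least $L/4$ each time, so the process stops. This proves (1) and (2).

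The projections to $\sigma$ of consecutive sets in the list $\tau_0,\alpha_1,\tau_1,\dots,\tau_m$ are within $O(1)$ of each other. So every point of $\sigma$ is within $O(1)$ of the overlap of one of these sets. The overlap of $\tau_i$ either lies within $O(1)$ of $\tau_i$, or has length $O(1)$ and lies within $O(1)$ of the overlap of a neighboring axis. This proves (3).
\end{proof}

\subsection{Contraction in the quotient}

\begin{proof}[Proof of Theorem \ref{thm:step}(3)]
Take $X=\Cay(G,S)$, and let $Y=\fgen a$ with $a\in A$. Every long subpath of $p_n$ contains a subpath labeled by a high power of $u$, and $Y$ avoids $u$. By Lemma \ref{lem:pigeonhole}, the overlap of an axis on a geodesic with endpoints in $Y$ therefore has length $O(1)$. For such a geodesic we must have $m=0$ in Lemma \ref{lem:ladder}. Hence $Y$ maps isometrically onto its image $\bar Y\subset Z$.

Let $\bar x,\bar z$ be vertices of $Z$, and let $p,q\in Y$ satisfy $\bar p\in\pi_{\bar Y}(\bar x)$ and $\bar q\in\pi_{\bar Y}(\bar z)$. We show that if $D$ is a large enough constant and $d(p,q)\geq D$, then $d(\bar x,\bar z)>d(\bar x,\bar Y)$. Since we allow $\bar x=\bar z$, this proves that $\bar Y$ is $D$--contracting. The terms $O(1)$ below do not depend on $D$.

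Lift geodesics $[\bar p,\bar x]$ and $[\bar q,\bar z]$ to geodesics $[p,x]$ and $[q,z]$. Then $p$ and $q$ are closest points of the quasi-convex set $Y$ to $x$ and $z$. If $D$ is large, a geodesic $\sigma=[x,z]$ consists of three parts, which follow $[x,p]$, $[p,q]$ and $[q,z]$ within $O(1)$. The overlap of an axis on $\sigma$ meets the middle part in length $O(1)$, so it cannot meet both outer parts. By (P3), $\sigma$ is reduced. Moreover, any overlap of length at least $L/4$ lies within $O(1)$ of an outer part.

Let $o_1,o_2$ be the points of the middle part at distances $D/3$ and $2D/3$ from its start, and let $\tau$ be a geodesic from $\bar x$ to $\bar z$. By Lemma \ref{lem:ladder}(3), $\tau$ passes within $O(1)$ of $\bar o_1$ and $\bar o_2$. These points lie within $O(1)$ of $\bar Y$, and they are at distance at least $D/3-O(1)$ because $Y$ embeds isometrically. Therefore
\[
d(\bar x,\bar z)\geq d(\bar x,\bar Y)+D/3-O(1),
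\]
which gives the claim when $D$ is large.
\end{proof}

\subsection{Walls in the quotient}
We now cubulate $\bar G$ using Wise's antipodal walls \cite{Wi04,Wi21}; compare \cite{FW}. Once Theorem \ref{thm:avoid} is available this follows known lines, and we give a direct proof.

Let $X$ be the $1$--skeleton of the cube complex given by Theorem \ref{thm:avoid} for the element $u$, subdivided twice. This choice does not depend on $n$. Now $L$ is an even integer, and we take the axes to be the translates of one combinatorial axis of $r_n$. There are finitely many orbits of hyperplanes, and their stabilizers avoid $u$. So Lemma \ref{lem:pigeonhole} gives one more property.
\begin{enumerate}[(P1)]
\setcounter{enumi}{3}
\item The overlap of the carrier of a hyperplane on an axis has length $O(1)$.
\end{enumerate}

A \textbf{link} is a subsegment of an axis of length $L/2$ which joins the midpoints of two edges. We give the edges of $Z$ the smallest equivalence relation in which $\bar e$ and $\bar e'$ are equivalent whenever $e$ and $e'$ are dual to the same hyperplane or are joined by a link. We will show that the equivalence classes are walls to which Theorem \ref{thm:sageev} applies.

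The image of an axis is a closed path of length $L$, and by the antipodal pairing it traverses each class an even number of times. The same is true of the image of the boundary of a square. These closed paths normally generate $\pi_1(Z)$, so every closed path traverses each class an even number of times. The classes form a $\bar G$--invariant partition of the edges. Hence there are finitely many orbits of classes, and the stabilizer of a class has finitely many orbits on it.

\begin{lemma}\label{lem:wallpath}
Let $e$ be an edge of $X$, and let $f$ be an edge of $Z$ equivalent to $\bar e$. There are a lift $e'$ of $f$ and hyperplanes $\Sigma_0,\dots,\Sigma_k$, all of whose dual edges map into the class of $f$, such that $\Sigma_0$ is dual to $e$ and $\Sigma_k$ is dual to $e'$. They can be chosen so that every geodesic $\sigma$ from the midpoint of $e$ to the midpoint of $e'$ is a concatenation $\sigma_0\lambda_1\sigma_1\cdots\lambda_k\sigma_k$ in which:
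\begin{enumerate}[(1)]
\item both endpoints of $\sigma_i$ are within $o(L)$ of $\Sigma_i$;
\item $\lambda_i$ has length $L/2-o(L)$ and lies within $O(1)$ of an axis; and
\item the overlap of any axis on $\sigma$ has length $o(L)$ or lies within $o(L)$ of a single $\lambda_i$.
\end{enumerate}
In particular, $\sigma$ is reduced.
\end{lemma}

\begin{proof}
Lifting a chain of equivalences gives a sequence $\Sigma_0,\ell_1,\Sigma_1,\dots,\ell_k,\Sigma_k$, where $\ell_i$ is a link on an axis $\alpha_i$ running from an edge dual to $\Sigma_{i-1}$ to an edge dual to $\Sigma_i$. Choose the sequence and the lift $e'$ so that $k$ is minimal.

We claim that $\alpha_i\neq\alpha_{i+1}$. Otherwise $\ell_{i+1}$ starts where $\ell_i$ ends, because an axis crosses $\Sigma_i$ only once. Then $\Sigma_{i+1}=h\Sigma_{i-1}$ for some $h\in N$. Deleting the two links and translating the rest of the sequence by $h^{-1}$ would decrease $k$.

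Let $x_i$ be the midpoint of $\ell_i$, and let $x_0$ and $x_{k+1}$ be the midpoints of $e$ and $e'$. By (P4), the carrier of $\Sigma_i$ projects to $\alpha_i$ within $O(1)$ of the end of $\ell_i$. If $i<k$, then $\alpha_{i+1}$ meets this carrier, so by (P1) it projects within $o(L)$ of the same point. The symmetric statements hold at the start of $\ell_i$. Thus $x_{i-1}$ and $x_{i+1}$ project within $o(L)$ of opposite ends of $\ell_i$.

It follows that $[x_{i-1},x_i]\cup[x_i,x_{i+1}]$ follows all but $o(L)$ of $\ell_i$ within $O(1)$, and has Gromov product $O(1)$ at $x_i$. Each segment $[x_i,x_{i+1}]$ has length at least $L/4-o(L)$, provided $k\geq1$. So $\sigma$ follows the broken geodesic through $x_0,\dots,x_{k+1}$ within $O(1)$. By (P1), the parts of $\sigma$ which follow consecutive links share length $o(L)$. Trimming these parts by $o(L)$ gives disjoint segments $\lambda_i$ satisfying (1) and (2).

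Apart from $o(L)$ at its ends, $\sigma_i$ lies within $O(1)$ of $\Sigma_i$. So by (P4) the overlap of an axis $\alpha$ on $\sigma$ meets each $\sigma_i$ in length $o(L)$. By (P1) it meets $\lambda_i$ in length $o(L)$ unless $\alpha=\alpha_i$. Since the overlap is an interval and $\alpha_i\neq\alpha_{i+1}$, this proves (3).
\end{proof}

\begin{corollary}\label{cor:walls}
Each equivalence class is quasi-convex in $Z$, and so is a wall.
\end{corollary}

\begin{proof}
Let $\tau$ be a geodesic between the midpoints of two edges of the class, and let $\sigma$ be given by Lemma \ref{lem:wallpath}. Its image $\bar\sigma$ lies within $L$ of the class. Axes map to closed paths of length $L$, so Lemma \ref{lem:ladder} shows that $\bar\sigma$ lies within $L$ of $\tau$. Since $\bar\sigma$ is a path joining the endpoints of the geodesic $\tau$, it follows that $\tau$ lies within $2L$ of $\bar\sigma$.
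\end{proof}

It remains to find enough separating walls. Let $\gamma$ be a lift to $X$ of a geodesic $\bar\gamma$ between two vertices of $Z$. We call the overlap of an axis on $\gamma$ \textbf{long} if it has length at least $L/3$. An edge $e$ of $\gamma$ is \textbf{good} if
\begin{enumerate}[(a)]
\item the overlap on $\gamma$ of the carrier of the hyperplane dual to $e$ has length at most $L/100$; and
\item $e$ is at distance at least $L/10$ from both endpoints of every long overlap.
\end{enumerate}

\begin{lemma}\label{lem:goodexist}
Every subsegment $J$ of $\gamma$ of length $2L$ contains a good edge.
\end{lemma}

\begin{proof}
We first find a subsegment $I\subset J$ of length $L/100$ whose edges all satisfy (b). If no long overlap comes within $L/4$ of the midpoint of $J$, center $I$ at that midpoint. Otherwise, by (P3), some long overlap is contained in $J$, and we center $I$ at its midpoint. Then $I$ is at distance at least $L/6-L/200$ from the endpoints of this overlap. By (P1), any other long overlap meets this one in length $o(L)$. So (b) holds.

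If an edge of $I$ fails (a), then the overlap of its carrier contains an endpoint of $I$, so the carrier passes within $O(1)$ of that endpoint. Only $O(1)$ hyperplanes do this, and distinct edges of $\gamma$ are dual to distinct hyperplanes. Hence some edge of $I$ is good.
\end{proof}

\begin{lemma}\label{lem:goodonce}
If $e$ is a good edge, then $\bar e$ is the only edge of $\bar\gamma$ in its class.
\end{lemma}

\begin{proof}
Let $\Sigma_0$ be dual to $e$. We begin with an observation.
\begin{itemize}
\item[$(\ast)$] No subsegment of $\gamma$ of length at least $0.48L$ which follows an axis within $O(1)$ has an endpoint within $0.03L$ of $\Sigma_0$.
\end{itemize}
Indeed, by (a) such an endpoint would be within $0.04L+O(1)$ of $e$. By (P3) it would also be within $0.02L+O(1)$ of an endpoint of a long overlap. This contradicts (b).

Suppose that $f\neq e$ is an edge of $\gamma$ with $\bar f$ equivalent to $\bar e$. Let $x$ and $y$ be the midpoints of $e$ and $f$. Lemma \ref{lem:wallpath} gives $h\in N$ and a geodesic $\sigma=\sigma_0\lambda_1\cdots\lambda_k\sigma_k$ from $x$ to $hy$.

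If $h=1$, we may take $\sigma\subset\gamma$. Since $\gamma$ crosses $\Sigma_0$ only once, we have $k\geq1$. Then $\lambda_1$ contradicts $(\ast)$.

If $h\neq1$, let $z\in\sigma$ be a center of the thin triangle with vertices $x,y,hy$. Up to $O(1)$, the geodesics $\gamma$ and $\sigma$ agree from $x$ to $z$, and $[y,hy]$ follows $\gamma$ from $y$ back to $z$ and then follows $\sigma$ from $z$ to $hy$. By (P2), some axis $\alpha$ has an overlap of length at least $0.99L$ on $[y,hy]$. Its overlaps on $\gamma$ and on $\sigma$ have length at most $L/2+o(L)$. So $\alpha$ follows each of $\gamma$ and $\sigma$ for a distance at least $0.49L-o(L)$, starting from $z$.

By Lemma \ref{lem:wallpath}(3), there is $i$ such that $z$ lies at most $o(L)$ before, and at most $0.01L+o(L)$ after, the start of $\lambda_i$. If $i=1$, then $z$ is within $0.01L+o(L)$ of $\Sigma_0$, and the part of $\gamma$ which follows $\alpha$ contradicts $(\ast)$. If $i>1$, then all but $o(L)$ of $\lambda_1$ precedes $z$, and the part of $\gamma$ which follows $\lambda_1$ contradicts $(\ast)$.
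\end{proof}

By Lemmas \ref{lem:goodexist} and \ref{lem:goodonce}, two vertices of $Z$ at distance at least $2jL$ are separated by at least $j$ walls. Corollary \ref{cor:walls} and Theorem \ref{thm:sageev} now show that $\bar G$ is cubulated. This completes the proof of Theorem \ref{thm:step}, with $w=w_n$ for any sufficiently large $n$.\qed

\section{Constructing the limit groups}\label{sec:limits}

We first record how contraction controls abelian subgroups.

\begin{lemma}\label{lem:centralizer}
Let $Q$ be a finitely generated torsion-free group and let $a\in Q\setminus\set1$. If $Y=\fgen a$ is undistorted and $\rho$--contracting for a sublinear $\rho$, then the centralizer of $a$ is cyclic.
\end{lemma}

\begin{proof}
Let $g$ commute with $a$. Put $s=d(g,Y)$ and $i=\lfloor s/\abs a\rfloor$, and take $p\in\pi_Y(g)$. Then $d(g,a^ig)=\abs{a^i}\leq s$ and $a^ip\in\pi_Y(a^ig)$. Hence $\abs{a^i}=d(p,a^ip)\leq\rho(s)$. The left side grows linearly in $s$, so $s$ is bounded independently of $g$. Thus $Y$ has finite index in the centralizer, which is therefore cyclic.
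\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:contraction}]
Let $G$ be the given group, and fix $S$ and $\rho$ as in Theorem \ref{thm:contraction}. We construct epimorphisms
\[
G=G_0\to G_1\to G_2\to\cdots
\]
of torsion-free cubulated hyperbolic groups, and take $Q$ to be their direct limit. Elements and subgroups keep their names when we pass to their images.

\smallskip
\emph{Steps.} The step from $G_k$ to $G_{k+1}$ is an application of Theorem \ref{thm:step}, to a subgroup $H$ and an element $t$ which are specified below. We let $A$ be the set of non-trivial elements of $G_k$ of length at most $k$. The theorem provides a constant $D_k$. We then choose $R_k\geq k$, larger than all earlier $R_i$, such that
\[
\rho(R_k)\geq D_k,
\]
and such that the ball of radius $R_k$ contains a non-trivial commutator of two elements of $H$. We take $G_{k+1}$ to be the quotient given by the theorem for $R=8R_k$. The image of $H$ is then still non-abelian. Since the $R_k$ increase, $G_k\to Q$ is injective on the ball of radius $8R_k$.

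\smallskip
\emph{Rounds.} We group the steps into rounds, one for each pair in an enumeration $(x_j,y_j)_{j\geq1}$ of $G\times G$. Round $j$ begins with a finite index normal subgroup $U_j$ of the current group, where $U_1=G$.

If $x_j$ and $y_j$ commute in the current group, the round has no steps. Otherwise put $H=\fgen{x_j,y_j}\cap U_j$. This subgroup is not cyclic, because it has finite index in a torsion-free non-abelian group. Choose generators $t_1,\dots,t_l$ of $U_j$, and perform one step for each $t_i$ in turn, always using the image of $H$. All the relators lie in $U_j$, and afterwards
\begin{equation}\label{eq:round}
U_j\leq\fgen{x_j,y_j}.
\end{equation}

To finish the round, we choose a finite index normal subgroup $U_{j+1}\leq U_j$ of the current group such that
\begin{equation}\label{eq:separate}
b\notin\fgen aU_{j+1}\quad\text{whenever }\abs a,\abs b\leq j\text{ and }b\notin\fgen a.
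\end{equation}
This is possible by Theorem \ref{thm:separable}, as cyclic subgroups are quasi-convex. All the groups $G_k$ are infinite and non-abelian, so they have infinitely many non-commuting pairs, and infinitely many steps are performed.

\smallskip
The limit $Q$ is torsion-free because every $G_k$ is. It is non-abelian by the choice of $R_0$, and hence not virtually cyclic.

\smallskip
\emph{Contraction.} Let $a\in Q\setminus\set1$ be represented by a word of length $k_0$, and put $Y=\fgen a$. This word represents an element of $A$ at every step $k\geq k_0$. So $G_k\to Q$ is isometric on $\fgen a$ for all $k\geq k_0$, and $Y$ is undistorted.

Let $x,z\in Q$ satisfy $d(x,z)\leq s=d(x,Y)$. After translating by a power of $a$, we have $1\in\pi_Y(x)$. Then $x$, $z$, $\pi_Y(x)$ and $\pi_Y(z)$ all lie in the ball of radius $4s$. Let $k\geq k_0$ be minimal with $s\leq R_{k+1}$. The map $G_{k+1}\to Q$ restricts to an isometry between the balls of radius $4s$, and it matches their intersections with $\fgen a$. As $\fgen a$ is $D_k$--contracting in $G_{k+1}$,
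\[
\diam\big(\pi_Y(x)\cup\pi_Y(z)\big)\leq D_k.
\]
If $k>k_0$, then $s>R_k$ and so $D_k\leq\rho(s)$. Hence $Y$ is $(\rho+D_{k_0})$--contracting, and $a$ is Morse.

\smallskip
\emph{Subgroups.} By Lemma \ref{lem:centralizer}, every abelian subgroup of $Q$ is cyclic. Any other subgroup contains the images of a pair $x_j,y_j$ which do not commute in $Q$, and hence do not commute in any $G_k$. By \eqref{eq:round}, it has finite index.

In particular $Q$ is noetherian, so it has no non-abelian free subgroup. As $Q$ is not virtually cyclic, it has no generalized loxodromic element \cite{Os16,DGO}.

\smallskip
\emph{Separability.} Only cyclic subgroups need to be considered. Suppose that $b\notin\fgen a$ in $Q$, where $a$ may be trivial. Represent $a$ and $b$ by words of length at most $j$. Then $b\notin\fgen a$ in every $G_k$, so \eqref{eq:separate} applies at the end of round $j$. Every later relator lies in $U_{j+1}$. Thus the finite quotient by $U_{j+1}$ factors through $Q$, and it separates $b$ from $\fgen a$.
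\end{proof}

\begin{remark}\label{rem:normal}
No non-trivial cyclic subgroup of $Q$ is normalized by a subgroup of finite index. Otherwise its centralizer would have finite index, and $Q$ would be virtually cyclic by Lemma \ref{lem:centralizer}. It follows that $Q$ is hereditarily just infinite.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:kargapolov}]
Apply the construction to the free group $G$ of rank two. The group $Q$ is $2$--generated, torsion-free, residually finite and noetherian. Every infinite virtually polycyclic group has an infinite abelian normal subgroup, so $Q$ is not virtually polycyclic by Remark \ref{rem:normal}.

The groups $G_k$ contain non-abelian free subgroups and $Q$ does not. So, however the choices are made, infinitely many steps impose a relator $r$ which is non-trivial in $G_k$. At such a step we could instead choose $R_k>\abs r$, and then $r$ would survive in the limit. Branching in this way gives $2^{\aleph_0}$ distinct kernels of maps $G\to Q$. A given countable group is the target of only countably many homomorphisms from $G$, so there are $2^{\aleph_0}$ isomorphism classes.
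\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sofic}]
Run the same construction, omitting \eqref{eq:separate} and taking each $U_j$ to be the whole group. As before, $Q$ is torsion-free and non-abelian, and its abelian subgroups are cyclic. By \eqref{eq:round}, any two non-commuting elements generate $Q$. So $Q$ is a torsion-free Tarski monster, and it is simple by the argument of Remark \ref{rem:normal}.

Every finite subset of $Q$, together with its partial multiplication table, lifts to some $G_k$. Since $G_k$ is residually finite by Theorem \ref{thm:separable}, this subset embeds in a finite group with the same partial multiplication.
\end{proof}

\end{document}
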